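\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\cO}{{\cal O}}
\newcommand{\hO}{\widehat{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cN}{{\cal N}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{Theorem}{THEOREM}
\newtheorem{Proposition}{PROPOSITION}
\newtheorem{Lemma}{LEMMA}
\newtheorem{Corollary}{COROLLARY}
\title{Quantization of Polarized Poisson Structures\\ in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Every smooth Poisson structure of type $(1,1)$, on a complex manifold or on a manifold with two complementary foliations, is shown to have a canonical star product with separation of variables, whatever its degeneracies.
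\end{abstract}

Star products go back to \cite{BFFLS}, and by Kontsevich's theorem \cite{Kon} every Poisson manifold has one. That theorem takes no account of polarizations. Tamarkin \cite[Theorem 1 and Corollary 1]{Tam} quantized every Poisson structure on $\R^2$ by a product which respects a given pair of polarizations and is equivariant under diffeomorphisms. In higher dimensions, products respecting the polarizations were constructed for nondegenerate structures by Karabegov \cite{K1} and by Bordemann and Waldmann \cite{BW}, and for special degenerate ones in \cite{Eng,LTW,K3,K4}. For an arbitrary structure, Karabegov \cite{K2} found a covariant formula up to order $h^3$ and asked for one to all orders. Existence, covariant or not, is stated as an open problem in \cite{K3,K4,K5}. Here we prove existence and covariance in all dimensions, with no assumption on the rank.

Let $M$ be a smooth manifold with a splitting $T_{\mathbf C}M=P\oplus Q$, given either by two complementary foliations or by a complex structure. We use local coordinates $z=(x^1,\dots,x^m,y^1,\dots,y^n)$ such that $P$ is spanned by the $\p_i=\p/\p x^i$ and $Q$ by the $\bp_j=\p/\p y^j$. In the complex case $y=\bar x$. Functions are complex-valued. A Poisson structure is {\em of type $(1,1)$} if it has the form
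$$\pi=\sum g^{ij}\,\p_i\wedge\bp_j .$$
On a complex manifold these are the K\"ahler--Poisson structures. A {\em star product with separation of variables} for $\pi$ is an associative product
\begin{equation}\label{star}
f*f'=ff'+\sum_{k\ge1}h^kC_k(f,f'),\qquad
C_k(f,f')=\sum_{\alpha,\beta\ne0}\tau_k^{\alpha\beta}\,\p^\alpha f\,\bp^\beta f',
\end{equation}
where each $C_k$ is a finite sum and $C_1(f,f')=\sum g^{ij}\p_if\,\bp_jf'$. If $f'$ is a function of $y$, associativity gives
\begin{equation}\label{rec}
C_k(f,f'f'')-f'C_k(f,f'')-f''C_k(f,f')=\sum_{0<l<k}C_l(C_{k-l}(f,f'),f'').
\end{equation}
So the lower terms determine the operator $C_k(f,\cdot)$ up to a vector field along $Q$.

We recall the nondegenerate theory. Write $\Phi_{i\bar j}=\p_i\bp_j\Phi$ and $\p\bp\Phi=\sum\Phi_{i\bar j}\,dx^i\wedge dy^j$. If $g$ is invertible, the symplectic form is locally $\omega=\p\bp\Phi$, where $\sum_jg^{ij}\Phi_{k\bar j}=\delta^i_k$.

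\begin{Proposition}[\cite{K1,Gam}]\label{kar}
Let $g$ be invertible. For every series $\Phi_h=h^{-1}\Phi+\Phi_0+h\Phi_1+\cdots$ there is a star product with separation of variables whose right multiplications are exactly the formal differential operators commuting with all $y^j$ and all $\bp_j+\bp_j\Phi_h$. It depends only on the form $\p\bp\Phi_h$, and interchanging $x$ and $y$ gives the opposite product. Its coefficients are universal polynomials over $\Q$ in the $g^{ij}$, the components of $\p\bp\Phi_h$ and their derivatives.
\end{Proposition}

By the last statement, the construction applies to formal power series over any $\Q$-algebra. If $U$ is an operator in $x$ alone and $e^{-\Phi_h}Ue^{\Phi_h}$ is a formal series of differential operators, then this series is a right multiplication. For example,
\begin{equation}\label{right}
f*\p_i\Phi_h=f\,\p_i\Phi_h+\p_if .
\end{equation}

Next we define our product when the rank is constant. We work with formal power series in $z$ over a field of characteristic zero. Suppose that an $r\times r$ minor $\Delta$ of $g$ is invertible and that all larger minors vanish. Let $x',y'$ be the coordinates which label the rows and the columns of $\Delta$. They can be completed by Casimir functions $c$ to a coordinate system. Regard $c$ as parameters. Then $\pi$ is nondegenerate in $x',y'$, with a leafwise form $\omega=\p\bp\Phi$. Put $J=\det(\Phi_{i\bar j})$ and define $\rho$ by
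$$J\,dx'\,dy'\,dc=\rho\,dx\,dy .$$
Hamiltonian vector fields preserve this volume form, which means that
\begin{equation}\label{rho}
\sum_ig^{ij}\p_i\log\rho=-\sum_i\p_ig^{ij},\qquad
\sum_jg^{ij}\bp_j\log\rho=-\sum_j\bp_jg^{ij}.
\end{equation}
These equations determine the leafwise differential $\vartheta$ of $\log\rho$. On the leaves, define $\psi=\sum_{k\ge1}t^k\psi_k$ recursively by
\begin{equation}\label{flow}
\frac{\p\psi}{\p t}=\log\rho+\log\frac{(\omega+\p\bp\psi)^r}{\omega^r},
\end{equation}
and put
\begin{equation}\label{pot}
\Phi_h=\frac1h\,\Phi+\frac12\log J+\sum_{k\ge2}B_kh^{k-1}\psi_k ,
\end{equation}
where $s/(e^s-1)=\sum B_ks^k/k!$. Only the derivatives of $\log\rho$ and $\log J$ matter. We call the product obtained by applying Proposition \ref{kar} to (\ref{pot}) on the leaves {\em canonical}.

A change of coordinates which respects $P$ and $Q$, on the whole space or on the leaves, adds to $\log J$ and to $\log\rho$ a function of $(x',c)$ and a function of $(y',c)$. Hence it does not change the canonical product. The coordinate fields along $x'$ lie in $P$ and those along $y'$ lie in $Q$. They are combinations of Hamiltonian fields with coefficients polynomial in $g$ and $\Delta^{-1}$. So the canonical product has the form (\ref{star}), and each of its coefficients $\tau=\tau_k^{\alpha\beta}$ is given by a formula
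\begin{equation}\label{rat}
\tau(g)=\Pi_\Delta(g)/\Delta^N ,
\end{equation}
where $N\ge1$ and $\Pi_\Delta$ is a differential polynomial over $\Q$. We fix such a formula for each minor. For $r=0$ we take $\Delta=1$ and $\Pi_\Delta=0$.

\begin{Theorem}\label{main}
Let $\pi$ be any smooth Poisson structure of type $(1,1)$ on $(M,P,Q)$. The canonical product, defined by {\rm(\ref{rat})} on the dense open set where the rank of $\pi$ is locally constant, extends to a smooth star product with separation of variables on all of $M$. The map sending $(\pi,P,Q)$ to this product commutes with diffeomorphisms and with restriction to open subsets.
\end{Theorem}

{\bf Remark 1.} If $\pi$ is nondegenerate, (\ref{flow}) is the K\"ahler--Ricci flow and
$$\Phi_h=\frac1h\,\frac{h\p_t}{1-e^{-h\p_t}}\,(\Phi+\psi)\Big|_{t=0}.$$
This choice is suggested by $\pi=(x+y)\p_x\wedge\p_y$. There the usual potential $\Phi/h$ produces a pole in $C_3$, whereas (\ref{pot}) is, up to linear terms, Stirling's series for $\log\Gamma((x+y)/h)$ and gives $x*y=xy+h(x+y)$. We shall see that this is essentially the only kind of degeneration in codimension one which needs the Bernoulli terms. The term $\frac12\log J$ is the familiar half-form correction. It makes the product continuous when the rank drops. \medskip

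We shall deduce Theorem \ref{main} from an algebraic statement. A {\em differential ring} will mean a commutative $\Q$-algebra $R$ with commuting derivations $\p_1,\dots,\p_m,\bp_1,\dots,\bp_n$. A {\em Poisson tensor} over $R$ is an $m\times n$ matrix $g$ for which $\pi$ satisfies the Jacobi identity. The Taylor map
$$T:R\to R[[z]],\qquad Tf=\sum_\gamma \frac{z^\gamma}{\gamma!}\,\p_z^\gamma f,$$
is an injective homomorphism of differential rings. If $R$ is a field, then $Tg$ has constant rank. Therefore (\ref{rat}), with $\Delta$ any nonzero minor of maximal size, defines an element $\tau(g)=\tau(Tg)(0)$ which does not depend on $\Delta$. For the same reason, associativity and independence of coordinates hold over any differential field. If $R$ is a domain, $\tau(g)$ is defined in its field of fractions.

A ring is {\em seminormal} \cite{Sw} if it is reduced and every solution of $b^3=c^2$ has the form $b=a^2$, $c=a^3$. If $a$ lies in a reduced extension of a seminormal ring $R$ and $a^2,a^3\in R$, then $a\in R$. From now on $\tau$ is one fixed coefficient.

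\begin{Theorem}\label{alg}
Let $g$ be a Poisson tensor over a seminormal differential ring $R$. There is a unique element $\tau(g)\in R$ which reduces to $\tau(g\bmod\fp)$ modulo every prime ideal $\fp$ stable under the derivations.
\end{Theorem}

{\em Proof of Theorem \ref{main} from Theorem \ref{alg}.} By the theorem of Joris \cite{Jor} (see \cite{DKP} for complex values), a function on an open subset of a Euclidean space is smooth as soon as its square and its cube are smooth. So the ring of smooth functions on a chart is seminormal, and Theorem \ref{alg} provides smooth coefficients $\tau_k^{\alpha\beta}$. In a reduced $\Q$-algebra the minimal primes are stable under all derivations and have zero intersection. Thus any identity between the coefficients may be checked in differential fields. This gives associativity, independence of coordinates, compatibility with restriction, and formula (\ref{rat}) where the rank is constant. \hfill$\Box$\medskip

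The proof of Theorem \ref{alg} has three steps. We show that $\tau$ has no poles in codimension one, then that it specializes correctly when the rank drops, and finally that these two facts put it in every seminormal ring. The first two steps rest on the next lemma. The idea of quantizing in a Lie algebroid on which $\omega$ is nondegenerate comes from \cite{NT,LTW}. The point here is that a square root of $\pi$ supplies such an algebroid.

\begin{Lemma}\label{frame}
Let $F$ be a differential field and $W\supset\Q$ a valuation ring of $F$ with maximal ideal $\fm$. Suppose that
\begin{equation}\label{sqrt}
\pi=\sum_{i=1}^rE_i\wedge E_{r+i},\qquad E_a=s_ae_a,\qquad s_i=s_{r+i}\in W\setminus\{0\},
\end{equation}
where $e_1,\dots,e_r$ lie along $P$ and $e_{r+1},\dots,e_{2r}$ lie along $Q$. Suppose that the coefficients of the $e_a$ and their first derivatives belong to $W$, and that the $e_a$ are independent modulo $\fm$. If $E_a(W)\subset W$ and $E_a(s_b)\in s_bW$ for all $a,b$, then $\tau(g)\in W$.
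\end{Lemma}

{\em Proof.} The $e_a$ span the image of $\pi$, which is closed under brackets. Since they are independent modulo $\fm$, each $[e_a,e_b]$ is a combination of them over $W$. Up to sign, the structure functions of the frame $E_a$ are $\Gamma_{abc}=\omega([E_a,E_b],E_c)$. We have
\begin{gather}
[E_a,E_b]=s_as_b[e_a,e_b]+\frac{E_a(s_b)}{s_b}E_b-\frac{E_b(s_a)}{s_a}E_a,\label{br}\\
\Gamma_{abc}+\Gamma_{bca}+\Gamma_{cab}=0,\label{cyc}
\end{gather}
the second because $d\omega=0$. By (\ref{br}), $\Gamma_{abc}\in W$ if $s_c$ divides $s_a$ or $s_b$. Otherwise $s_a$ and $s_b$ divide $s_c$, so the last two terms of (\ref{cyc}) lie in $W$, and again $\Gamma_{abc}\in W$.

The divergence of $E_a$ with respect to $\rho\,dx\,dy$ equals its divergence with respect to $\omega^r$ on the leaves. Hence
\begin{equation}\label{theta}
\vartheta(E_a)=-\tr(\operatorname{ad}E_a)-s_a\dv e_a-e_a(s_a),
\end{equation}
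where the trace is taken in the frame $E_b$ and $\dv$ refers to $dx\,dy$. As $e_a(s_a)=E_a(s_a)/s_a$, we get $\vartheta(E_a)\in W$.

Let $L$ be the leaf of $Tg$ through the origin, a formal manifold over $F$. Put $\iota f=Tf|_L$ for $f\in F$. The $E_a$ induce a frame on $L$, and $E_a\iota f=\iota(E_af)$. Let $\cA$ be the ring of functions $\varphi$ on $L$ such that $(E_{a_1}\cdots E_{a_k}\varphi)(0)\in W$ for all words, including the empty one. It is stable under the $E_a$. It contains $\iota(W)$, and hence the restrictions of the coordinates $z$. Since $\Gamma_{abc}\in W$, it suffices to test symmetrized words. Therefore the map
$$\varphi\mapsto\Big(\exp\big(\textstyle\sum\zeta^aE_a\big)\varphi\Big)(0)$$
identifies $\cA$ with $W[[\zeta]]$, and the $E_a$ form a frame of $W[[\zeta]]$.

So $L$, its two polarizations, the nondegenerate form $\omega$ and the closed form $\vartheta$ are all defined over $W$. The formal Frobenius theorem and Poincar\'e lemma hold over any $\Q$-algebra. Hence the canonical product on $L$ is defined over $W$, and $\alpha!\beta!\,\tau_k^{\alpha\beta}(g)=C_k(x^\alpha,y^\beta)(0)\in W$. \hfill$\Box$

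\begin{Proposition}\label{normal}
If $R$ is a Noetherian normal differential domain, then $\tau(g)\in R$.
\end{Proposition}

{\em Proof.} The ring $R$ is the intersection of its localizations at primes of height one. So we may replace it by a discrete valuation ring $\cO$, with uniformizer $u$ and residue field $\kappa$. The Smith normal form of $g$ gives
$$\pi=\sum_{i=1}^ru^{d_i}e_i\wedge e_{r+i},\qquad d_i\ge0,$$
with $e_a$ defined over $\cO$ and independent modulo $u$. Put $d_{r+i}=d_i$. If all $d_i$ vanish, Lemma \ref{frame} applies with $W=\cO$. Suppose that $d=\sum_{i\le r}d_i>0$. Hamiltonian fields preserve $\pi^r=\pm r!\,u^de_1\wedge\dots\wedge e_{2r}$, so they preserve the ideal $(u)$. The Hamiltonian fields of the coordinates span the same $\cO$-module as the $u^{d_a}e_a$. Thus $e_a(u)\in(u)$ whenever $d_a=0$.

Suppose that $e_a(u)\in(u)$ also whenever $d_a=1$. Put $W=\cO[u^{1/2}]$ and $s_a=u^{d_a/2}$. Then $E_a(u)\in uW$ for all $a$, and Lemma \ref{frame} applies.

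There remains the case in which $d_a=1$ and $e_a(u)$ is a unit for some $a$. By symmetry we may assume that this $e_a$ lies along $Q$. The Taylor map followed by reduction gives a homomorphism $\cO\to\hO=\kappa[[z]]$ which sends $u$ to a nonunit with nonzero linear term. It is injective, and an element of $\cO[u^{-1}]$ lies in $\cO$ if its image lies in $\hO$. So it suffices to show that the canonical product on $\hO[u^{-1}]$ preserves $\hO$. We call an object {\em regular} if it is defined over $\hO$, and we freely replace $u$ by other generators of $(u)$. \smallskip

{\em 1) The normal form of $\pi$.} Consider the regular Poisson vector field $Z=u^{-1}\{\cdot,u\}$. Its value at the origin is not in the image of $\pi(0)$, because its component along the partner of $e_a$ is $\pm e_a(u)$. This remains true when $u$ is multiplied by a unit. By the formal version of Weinstein's splitting theorem \cite{Wei},
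$$\pi=\sum\p_{q_i}\wedge\p_{p_i}+\pi_\perp(w),\qquad \pi_\perp(0)=0 .$$
The ideal $(u)$ is stable under $\p_{q_i}$ and $\p_{p_i}$, so we may take $u=u(w)$. The rank of $\pi$ modulo $u$ equals its rank at the origin, so $u$ divides $\pi_\perp$.

Choose $s(w)$ with $s(0)=0$ and $Z(s)=1$, and write $\{s,\cdot\}=uZ'$. Then $Z(u)=Z'(s)=0$, $Z'(u)=1$ and $[Z,Z']=0$. So there are coordinates $(s,u,c)$ in the $w$-space with $Z=\p_s$ and $Z'=\p_u$. The functions $c$ commute with $s$ and $u$. Their mutual brackets are killed by $\{s,\cdot\}=u\p_u$ and are divisible by $u$, hence vanish. Thus the $c$ are Casimirs, and on the leaves
$$\omega=\sum dq_i\wedge dp_i+\frac{ds\wedge du}{u}.$$

{\em 2) The polarizations.} The $e_b$ span the distribution $dc=0$. So suitable $r$ of the $x$'s and $r$ of the $y$'s are coordinates on the leaves. We call them $x,y$ and treat $c$ as parameters. The form $u\omega$ is of type $(1,1)$, whence
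$$d_ys\wedge d_yu\equiv0,\qquad d_xs\wedge d_xu\equiv0\pmod u .$$
Since $d_yu(0)\ne0$, the first congruence says that $s$ is congruent modulo $u$ to a function of $x$. Its differential is nonzero at the origin, and we take it as $x^1$. The second congruence then says that $(u)$ is stable under $\p_2,\dots,\p_r$. So we may take $u=u(x^1,y)$.

For the original uniformizer of $\cO$, either one of $e_1(u),\dots,e_r(u)$ is a unit or all of them lie in $(u)$. In the first case $(u)$ has a generator $x^1+\eta(y)$, and in the second a generator $\eta(y)$. Take $\eta$ as $y^1$. The form $ds\wedge du/u$ changes by a regular form when $u$ is multiplied by a unit or a multiple of $u$ is added to $s$. Therefore we may assume that
$$u=y^1+\epsilon x^1,\quad \epsilon\in\{0,1\},\qquad \Phi=\Theta(x^1,y^1)+G,$$
where $G$ is regular, $\p_1G(0)=0$, and $\Theta$ is $x^1\log u$ for $\epsilon=0$ and $u\log u-u$ for $\epsilon=1$. In both cases $\p_1\Theta=\log u$. Note that $uJ$ and $\rho/J$ are units of $\hO$. \smallskip

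{\em 3) The potential.} Put $u_t=u-\epsilon t$ and write $\Phi+\psi=\Theta(x^1-t,y^1)+G^t$. Equation (\ref{flow}) becomes
$$\p_tG^t=\log\frac\rho J+\log\Big(\det(G^t_{i\bar j})_{i,j\ge2}+u_t\det(G^t_{i\bar j})\Big),\qquad G^0=G .$$
At $t=0$ the argument of the last logarithm is the unit $uJ$. Hence all coefficients of $G^t$ are regular. Thus $\psi_k\equiv(-\p_1)^k\Theta/k!$ and $\log J\equiv-\p_1\Theta$ modulo regular functions. Since $B_1=-\frac12$ and $B_k=0$ for odd $k\ge3$, we obtain
$$\Phi_h\equiv\frac1h\,\frac{h\p_1}{e^{h\p_1}-1}\,\Theta+\frac1h\,G\pmod{\hO[[h]]}.$$
Consequently $(e^{h\p_1}-1)\Phi_h\equiv\log u+\p_1G$ modulo $h\hO[[h]]$. \smallskip

{\em 4) Regularity of the product.} We argue as in Karabegov's extension criterion \cite{K4}. By step 3, the right multiplications
$$U_1=\exp\big((e^{h\p_1}-1)\Phi_h\big)\,e^{h\p_1},\qquad U_i=h\p_i\Phi_h+h\p_i\quad(i\ge2)$$
are regular. Modulo $h$ the functions $U_i1$ are $\varphi_1=ue^{\p_1G}$ and $\varphi_i=\p_iG$. The determinant $\det(\bp_j\varphi_i)=\varphi_1J$ is a unit.

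Suppose that $C_1,\dots,C_{k-1}$ are regular, and let $f\in\hO$. By (\ref{rec}), $C_k(f,\cdot)$ is the sum of a regular operator and a vector field along $Q$. The identity $f*U_i1=U_if$ shows that all $C_k(f,\varphi_i)$ are regular. So the vector field is regular as well, and so is $C_k$. \hfill$\Box$\medskip

We now turn to what happens when the rank drops.

\begin{Proposition}\label{spec}
Let $F$ be a differential field with a valuation $v$, of any rank and trivial on $\Q$, such that $v(\p f)\ge v(f)$ for all $f$ and each of the $m+n$ derivations $\p$. Let $W$ be its valuation ring. If $g$ is a Poisson tensor over $W$ with residue $\bar g$, then $\tau(g)\in W$, and the residue of $\tau(g)$ is $\tau(\bar g)$.
\end{Proposition}

{\em Proof.} Bring $g$ to diagonal form over $W$. If the value of a diagonal entry $\lambda$ is not divisible by $2$, adjoin $\sqrt\lambda$. This does not change the residue field, and it preserves the hypothesis, since $v(f+f'\sqrt\lambda)=\min(v(f),v(f'\sqrt\lambda))$. Absorbing units into the $e_a$, we arrive at (\ref{sqrt}), with $E_a(s_b)\in s_as_bW$. Lemma \ref{frame} gives $\tau(g)\in W$. We keep the notation of its proof.

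Call the index $a$ {\em small} if $s_a\in\fm$, and {\em large} otherwise. Now (\ref{br}) gives $\Gamma_{abc}\in s_as_bs_c^{-1}W$. Thus $\Gamma_{abc}\in\fm$ if $a,b$ are small and $c$ is large. Using (\ref{cyc}), we also get $\Gamma_{abc}\in\fm$ if exactly one index is small, or if all three are. So modulo $\fm$ the small fields commute, the large fields are closed under brackets, and the bracket of a large field with a small one is a combination of small ones.

Let $\bar L$ be the formal manifold with ring of functions $(W/\fm)[[\zeta]]$, the reduction of $L$. The residue of $\tau(g)$ is computed from the reduced product on $\bar L$, applied to the functions $x^\alpha,y^\beta$. Let $S$ be the leaf of $T\bar g$ through the origin. The functions $z$ define a submersion $\bar L\to S$ which kills the small fields and maps the large ones to a symplectic frame of $S$. It respects the polarizations, and the structure functions are pulled back from $S$. By (\ref{theta}), the reduction of $\vartheta$ vanishes on the small fields. By (\ref{rho}), it is then the pull-back of the form $\vartheta_S$ associated with $\bar g$. We must show that on functions pulled back from $S$ the product of $\bar L$ coincides with the canonical product $*_S$.

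Let $\cN$ be the module spanned by the small fields over the functions on $S$. Its elements commute. Lift vector fields from $S$ to the span of the large fields. The lifts act on $\cN$ by brackets and define a flat connection, which preserves $\omega$ because $d\omega=0$. Take the flat sections which equal the small $E_a$ at the origin, and the lifts of the coordinate fields of $S$. Together they form a commuting frame of $\bar L$. So we obtain coordinates $(x,y,q,p)$, where $x,y$ now denote leaf coordinates on $S$, such that
$$\omega=\omega_S+dq\wedge dp .$$
In vector notation, $P$ is spanned by $\p_x$ and $\p_q-\nu\p_p$, and $Q$ by $\p_y$ and $\p_p-\mu\p_q$. Here $\mu,\nu$ are matrices of functions on $S$ which vanish at the origin. They are symmetric because $P$ and $Q$ are Lagrangian. Integrability of $P$ and $Q$ gives $\mu=\mu(x)$ and $\nu=\nu(y)$. Hence $(x,\xi;y,\eta)$, where
$$\xi=q+\mu p,\qquad\eta=p+\nu q,$$
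are coordinates adapted to the polarizations.

Put $\Xi=q\cdot p+\frac12p\cdot\mu p+\frac12q\cdot\nu q$. Then
$$d\Xi=\big(p\cdot d\xi-\tfrac12p\cdot(d\mu)p\big)+\big(q\cdot d\eta-\tfrac12q\cdot(d\nu)q\big).$$
The differential of the second bracket is $dq\wedge dp$, so $\Phi=\Phi^S+\Xi$ is a potential. Comparing volume forms, we find $J=J_S\det(1-\nu\mu)^{-1}$. The solution of (\ref{flow}) on $\bar L$ is the pull-back of the solution on $S$. Therefore
$$\Phi_h=\Phi_h^S+\log\Lambda,\qquad \Lambda=\det(1-\nu\mu)^{-1/2}\,e^{\Xi/h}.$$

The function $\Lambda$ is a kernel of Mehler's type. In the coordinates $(x,\xi;y,\eta)$ we have $p=(1-\nu\mu)^{-1}(\eta-\nu\xi)$ and $\p_\xi\Xi=p$. With $\mu_i=\p\mu/\p x^i$, this gives
$$
\frac{\p_{x^i}\Lambda}{\Lambda}
=-\frac{p\cdot\mu_ip}{2h}+\frac12\tr\big((1-\nu\mu)^{-1}\nu\mu_i\big)
=-\frac h2\,\frac{(\p_\xi\cdot\mu_i\p_\xi)\Lambda}{\Lambda}.
$$
So $U=h\p_{x^i}+\frac{h^2}2\p_\xi\cdot\mu_i\p_\xi$ annihilates $\Lambda$. The right multiplication $e^{-\Phi_h}Ue^{\Phi_h}$ therefore sends a function $f(x,y)$ to $h(\p_if+f\p_i\Phi_h^S)$. By (\ref{right}),
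\begin{equation}\label{same}
f*\p_i\Phi^S_h=f*_S\p_i\Phi^S_h .
\end{equation}
Suppose that $*$ and $*_S$ agree modulo $h^k$ on functions on $S$. By (\ref{rec}), $C_k(f,\cdot)-C_k^S(f,\cdot)$ acts on such functions as a combination of the $\bp_j$. By (\ref{same}), it kills all $\p_i\Phi^S$. Since $(\Phi^S_{i\bar j})$ is invertible, it vanishes. \hfill$\Box$\medskip

We need this proposition in a uniform version.

\begin{Lemma}\label{unif}
Fix an $r\times r$ minor $\Delta$. For every $\ell$ there is $\ell'$ with the following property. Let $F$ be a differential field with a real valuation $w$, trivial on $\Q$, such that $w(\p f)\ge w(f)-1$ for all $f$ and each derivation $\p$. Let $g$ be a Poisson tensor over $F$ with $w(g^{ij})\ge0$ and $w(\Delta)\le\ell$, all of whose minors of size $r+1$ have value at least $\ell'$. Then
$$w\big(\Delta^N\tau(g)-\Pi_\Delta(g)\big)\ge\ell .$$
\end{Lemma}

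{\em Proof.} Otherwise, take a counterexample for each $\ell'=1,2,\dots$ and form their ultraproduct over a nonprincipal ultrafilter. The function $\tau$ commutes with ultraproducts, since it is given by finitely many formulas (\ref{rat}). The valuation takes values in an ultrapower of $\R$. Divide this group by the convex subgroup of finite elements. The resulting valuation satisfies the hypothesis of Proposition \ref{spec}. For it, $\Delta$ is a unit and all larger minors lie in $\fm$. So $\Delta^N\tau(g)-\Pi_\Delta(g)\in\fm$. Hence the values of this expression in the counterexamples are unbounded, a contradiction. \hfill$\Box$\medskip

Let $\cR$ be the $\Q$-algebra generated by the Taylor coefficients of $g$, subject to the Jacobi identity. A homomorphism $\cR\to K$ is the same as a Poisson tensor over $K[[z]]$. For $\fp\in\Spec\cR$ with residue field $\kappa(\fp)$, let $g_\fp$ be the corresponding tensor. By Proposition \ref{normal}, $\tau(g_\fp)\in\kappa(\fp)[[z]]$. We denote its constant term by $\tau(\fp)$.

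\begin{Lemma}\label{cons}
$\Spec\cR$ is a finite union of sets $\Sigma_i=\{\fp:\ I_i\subset\fp,\ b_i\notin\fp\}$, with $I_i$ a finite subset of $\cR$ and $b_i\in\cR$, such that $\tau(\fp)=a_i/b_i$ on $\Sigma_i$ for some $a_i\in\cR$.
\end{Lemma}

{\em Proof.} Fix a prime $\fq$. Let $\Delta$ be a nonzero minor of $g_\fq$ of maximal size $r$. Let $z^\gamma$ be a monomial of lowest degree in $\Delta^N(g_\fq)$. Let $b,a\in\cR$ be the coefficients of $z^\gamma$ in $\Delta^N$ and in $\Pi_\Delta$. Put $\ell=|\gamma|+1$ and take $\ell'$ from Lemma \ref{unif}. Let $I$ consist of the coefficients of degree less than $|\gamma|$ in $\Delta^N$, and of those of degree less than $\ell'$ in the minors of size $r+1$.

The set $\Sigma$ defined by $I$ and $b$ contains $\fq$. For $\fp\in\Sigma$, apply Lemma \ref{unif} to $g_\fp$, with $w$ the order of vanishing at the origin. Comparing the coefficients of $z^\gamma$, we get $b\,\tau(\fp)=a$. The sets $\Sigma$ are open in the constructible topology, in which $\Spec\cR$ is compact. \hfill$\Box$

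\begin{Lemma}\label{val}
Let $V\supset\Q$ be a valuation ring and $g$ a Poisson tensor over $V[[z]]$, with residue $\bar g$. Then $\tau(g)(0)\in V$, and its residue is $\tau(\bar g)(0)$.
\end{Lemma}

{\em Proof.} First let $V$ have rank one, with fraction field $K$ and valuation $v$. After an extension, we may assume that $K$ is complete and that its value group is dense in $\R$. For $\delta>0$ in the value group, consider the Tate algebra of series $f=\sum f_\gamma z^\gamma$ over $K$ with $v(f_\gamma)+\delta|\gamma|\to\infty$. It contains $V[[z]]$, is stable under the derivations, and is Noetherian and factorial \cite[5.2.6]{BGR}. By Proposition \ref{normal} it contains $\tau(g)$. Its Gauss valuation
$$w_\delta(f)=\min_\gamma\big(v(f_\gamma)/\delta+|\gamma|\big)$$
satisfies $w_\delta(\p f)\ge w_\delta(f)-1$.

Let $\Delta$ be a minor of maximal size with $\Delta(\bar g)\ne0$. Then $w_\delta(\Delta)\le\ord\Delta(\bar g)$, while the values of the larger minors tend to infinity as $\delta\to0$. By Lemma \ref{unif},
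$$w_\delta\big(\Delta^N\tau(g)-\Pi_\Delta(g)\big)\to\infty\qquad(\delta\to0).$$
In particular $w_\delta(\tau(g))$ stays bounded below, so $\tau(g)\in V[[z]]$. The same limit shows that $\Delta^N\tau(g)-\Pi_\Delta(g)$ has zero residue. So the residue of $\tau(g)$ is $\tau(\bar g)$.

Now let $V$ be arbitrary. Its primes form a chain, and $\tau(\fp)\in\kappa(\fp)$ is defined for each of them. Call a pair $\fp\subset\fq$ {\em good} if $\tau(\fp)$ lies in $V_\fq/\fp V_\fq$ and has residue $\tau(\fq)$. This relation is transitive. A pair of adjacent primes is good, by the case of rank one. A pair whose images in $\Spec\cR$ lie in the same $\Sigma_i$ is good, by Lemma \ref{cons}.

The sets $\Sigma_i$ are defined by finitely many elements of $\cR$. Each of them whose image in $V$ is a nonzero nonunit determines two adjacent primes: the largest one not containing it and the smallest one containing it. Arrange all these primes, together with $0$ and the maximal ideal, in a finite chain. Two consecutive members either are adjacent or contain the same defining elements. In both cases they form a good pair. Hence $0$ and the maximal ideal form a good pair. \hfill$\Box$\medskip

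The last step uses valuation rings to recognize an element of the seminormalization; compare \cite{HK}. An integral ring extension is {\em subintegral} if it induces a bijection of the spectra and isomorphisms of all residue fields. By Swan's theorem \cite[\S2]{Sw}, each element of such an extension lies in a subring obtained by finitely many steps of the form $A\subset A[a]$ with $a^2,a^3\in A$. \medskip

{\em Proof of Theorem \ref{alg}.} Uniqueness holds because the minimal primes of $R$ are stable under the derivations and have zero intersection.

Let $A_i$ be the reduced ring of functions on $\Sigma_i$. The ring $\cR_{\rm red}$ embeds in $\prod A_i$. Let $\cR'$ be the subring of the product generated by $\cR_{\rm red}$ and $\tau=(a_i/b_i)_i$. For each $\fp\in\Spec\cR$ there is a homomorphism $\chi_\fp:\cR'\to\kappa(\fp)$ which extends the natural map and sends $\tau$ to $\tau(\fp)$. Every minimal prime of $\cR'$ is contracted from $\prod A_i$, so it is the kernel of some $\chi_\fp$.

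By Lemma \ref{val}, $\tau(\fp)$ lies in every valuation ring of $\kappa(\fp)$ containing $\cR/\fp$. So it is integral over $\cR/\fp$. The values at $\tau$ of monic polynomials over $\cR$ thus form a multiplicative subset of $\cR'$ which meets every minimal prime. Such a set contains $0$. Hence $\cR'$ is integral over $\cR_{\rm red}$.

Let $\fq'$ be any prime of $\cR'$, and let $\fq$ be its preimage in $\cR$. Choose $\fp$ with $\ker\chi_\fp\subset\fq'$, and a valuation ring $V$ of $\kappa(\fp)$ which contains $\chi_\fp(\cR')$ and is centered at $\fq'$. By Lemma \ref{val}, the map from $\cR'$ to the residue field of $V$ sends $\tau$ to $\tau(\fq)$. So $\fq'=\ker\chi_\fq$. It follows that $\cR_{\rm red}\subset\cR'$ is subintegral.

Now let $g$ be a Poisson tensor over a seminormal differential ring $R$. The series $Tg$ defines a homomorphism $\cR\to R$. Let $\widetilde R$ be the product of the fraction fields of $R/\fp$, over all primes $\fp$ stable under the derivations. The maps $\chi$ extend our homomorphism to $\cR'\to\widetilde R$, and the image of $\tau$ has the components $\tau(g\bmod\fp)$. An element of $\widetilde R$ whose square and cube lie in $R$ lies in $R$. By Swan's theorem, the image of $\tau$ lies in $R$. \hfill$\Box$\medskip

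Theorem \ref{alg} applies to other rings as well.

\begin{Corollary}
{\rm1)} The canonical product extends to formal Poisson structures $\pi_0+h\pi_1+\cdots$ of type $(1,1)$, and it remains equivariant.

{\rm2)} If $\pi$ is polynomial, or analytic, then so are the coefficients of its canonical product.

{\rm3)} If $m=n=1$, these coefficients are universal differential polynomials in $g$.
\end{Corollary}

{\em Proof.} The ring of formal power series over a seminormal ring is seminormal \cite{BN}. So for 1) we apply Theorem \ref{alg} to $C^\infty[[\lambda]]$ on each chart and then put $\lambda=h$. For 2), note that polynomial rings and rings of convergent power series are normal. For 3), the Jacobi identity is vacuous, and we apply Theorem \ref{alg} to the ring of differential polynomials in $g$. \hfill$\Box$\medskip

{\bf Remark 2.} Part 3) gives an equivariant polydifferential formula on the plane, as in \cite{Tam}; we do not claim that the two formulas coincide. In higher dimensions we have shown that the coefficients are subintegral over the ring of differential polynomials in $g$, and we do not claim that they belong to it. Nor have we proved that every star product with separation of variables arises from a formal Poisson structure, as it does on the plane \cite[Proposition 2]{Tam}.

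\end{document}
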